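# LIMITS OF NATURAL MEASURES IN THE QUADRATIC FAMILY — A DESCRIPTION AT EVERY PARAMETER

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $\mu_b$ be the natural measure of $f_b(x)=1-bx^2$. For every parameter $a$ we determine all weak\* limits of $\mu_b$ as $b\to a$. They are precisely the $f_a$-invariant probability measures on an explicit compact set $K_a$. It follows that $b\mapsto\mu_b$ is continuous exactly at the hyperbolic, period-doubling and infinitely renormalizable parameters.

We also determine the joint limits of measure and entropy, at every Collet–Eckmann parameter and at every parameter without an absolutely continuous invariant probability measure. In particular, absolutely continuous natural measures with entropy bounded away from zero can converge to a measure with a prescribed singular part. This confirms an expectation of Dobbs and Todd.

## 1. Definitions, statements and related results

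1.1. **Introduction.** Let $f_a(x)=1-ax^2$, $0<a\le2$, act on $I=[-1,1]$, and put $\xi_n(a)=f_a^n(0)$. A measure is *natural* for $f_a$ if it is the weak\* limit of $\frac1n\sum_{k<n}\delta_{f_a^k(x)}$ for a set of $x$ of positive Lebesgue measure. There is at most one such measure $\mu_a$, and if it exists the convergence holds almost everywhere [BL91].

Almost every $f_a$ either has an attracting cycle or is *stochastic*, that is, has an absolutely continuous invariant probability measure (*acip*) [Lyu02]. So $\Psi:a\mapsto\mu_a$ is defined almost everywhere. We study its cluster sets
$$\mathcal L(a)=\{\lim\mu_{b_n} : b_n\to a,\ b_n\ne a\}.$$

We write $\delta_\Gamma$ for the invariant probability measure on a cycle $\Gamma$, and $\mathcal M_a(K)$ for the set of $f_a$-invariant probability measures on $K$. A parameter is *Misiurewicz–Thurston* (MT) if its critical orbit lands on a repelling cycle. It is *Collet–Eckmann* (CE) if, for some $c,\lambda>0$,
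$$D_k(a):=|Df_a^k(1)|\ge ce^{\lambda k}\qquad(k\ge0).\tag{1.1}$$
Our starting point is the following result.

**Theorem** (Thunberg [Thu98]). *If $a$ is a Benedicks–Carleson parameter, then $\mathcal L(a)$ contains $\delta_\Gamma$ for every repelling cycle $\Gamma$, and it contains $\mu_a$ if the critical point is generic for $\mu_a$. If $a$ is MT and its critical orbit lands on $\Gamma$, then $\delta_\Gamma\in\mathcal L(a)$. These limits are attained along superstable parameters.*

A *window* of period $p$ is a maximal parameter interval on which $f_b$ is renormalizable with period $p$ and fixed combinatorics, that is, the real trace of a small Mandelbrot copy. We count $(0,2]$ as the window of period 1 and take interiors relative to it. For $b$ in a window $W$, to the right of its superstable centre, let
$$C_W(b)=\bigcup_{j=1}^p[\xi_j(b);\xi_{j+p}(b)],$$
where $[x;y]$ is the interval with endpoints $x,y$. This set is forward invariant and depends continuously on $b$. We divide the parameters into three types.

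- **Type I.** $f_a$ has an attracting cycle or a cycle of multiplier $-1$. Let $K_a$ be that cycle.
- **Type II.** $f_a$ is infinitely renormalizable. Let $K_a=\bigcap_{W\ni a}C_W(a)$ be the solenoid.
- **Type III.** All other parameters. Let $W(a)$ be the smallest window having $a$ in its interior, and $K_a=C_{W(a)}(a)$.

A type III parameter is an *edge* if it is an endpoint of a window smaller than $W(a)$. Edges are the saddle-node and crisis parameters. At every other parameter $K_a$ is the topological attractor of $f_a$.

1.2. **Theorems and corollaries.**

**Theorem A.** *For every $a\in(0,2]$,*
$$\mathcal L(a)=\mathcal M_a(K_a).$$
*If $a$ is of type II or III, every measure in this set is a limit along each of the following classes:*

(i) *superstable parameters;*

(ii) *MT parameters;*

(iii) *CE parameters outside any prescribed Lebesgue null set.*

The set $\mathcal M_a(K_a)$ is a single point in types I and II, and is infinite in type III. Hence:

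**Corollary 1.** *$\Psi$ is continuous at $a$ if and only if $a$ is of type I or II. At a parameter of type III, no restriction of $\Psi$ to a set of full measure has a limit.*

We next keep track of the entropy $h(\mu_b)$, which for an acip equals the Lyapunov exponent. The absolutely continuous part $\nu^{ac}$ of an $f_a$-invariant measure $\nu$ is invariant. So it is either zero or $t\mu_a$ with $\mu_a$ an acip, and we set $h(\nu^{ac})=0$ or $t\,h(\mu_a)$ accordingly.

**Theorem B.** *If $b_n\to a$ are stochastic and $\mu_{b_n}\to\nu$, then $\limsup h(\mu_{b_n})\le h(\nu^{ac})$.*

**Theorem C.** *Suppose that $a$ is CE, or that $a$ is of type II or III and $f_a$ has no acip. Then the set of limits of $(\mu_b,h(\mu_b))$, as $b\to a$ through stochastic parameters, is exactly*
$$\{(\nu,\eta):\ \nu\in\mathcal M_a(K_a),\ 0\le\eta\le h(\nu^{ac})\}.$$
*Every such pair is a limit along each of the classes* (ii) *and* (iii).

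**Corollary 2.** *Let $a$ be CE, $\nu\in\mathcal M_a(K_a)$ and $0\le t\le1$. There are MT parameters $b_n\to a$ with*
$$\mu_{b_n}\to t\mu_a+(1-t)\nu,\qquad h(\mu_{b_n})\to t\,h(\mu_a).$$
*The Lyapunov exponents of the nearby acips accumulate on the whole interval $[0,h(\mu_a)]$ and nowhere else.*

*Remark* 1. If $a$ is of type III, the parameters we construct in (ii) and (iii) lie in no window smaller than $W(a)$. In particular, they are non-renormalizable when $f_a$ is.

*Remark* 2. Theorems A and B have no exceptional parameters. Theorem C leaves out the stochastic maps that are not CE, which form a null set [AM05]. We have not been able to decide whether its formula holds for them.

1.3. **Related results.** On parameter sets with uniform expansion constants, $\Psi$ is continuous [RS92], [Tsu96], [FT09]. Discontinuity at $a=2$ was shown by Tsujii [Tsu96]. Hofbauer and Keller [HK90], [HK95] prescribed the critical orbit to obtain singular natural measures and maximal oscillation. Talebi [Tal22] studied the analogous phenomena for rational maps.

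The closest work is that of Dobbs and Todd [DT23]. They showed that instability persists among non-renormalizable Misiurewicz maps, with very general limit measures, and that removing a null set does not cure it. In the non-renormalizable setting Theorem A overlaps with their result; what it adds is the exact cluster set at every parameter.

Dobbs and Todd also proved that a limit of acips with entropy bounded below has a non-zero absolutely continuous part. Theorem B is a quantitative form of this, in the spirit of [BCS22] and [DL25]. In a piecewise smooth model family they found such a limit that also has an atom, and they expected the same to occur for quadratic maps. Corollary 2 confirms this at every CE parameter, and Theorem C shows that the bound in Theorem B is the only restriction there.

Among the tools, Lemma 1 is a real version of the usual argument with Montel's theorem. The proof of Lemma 2 adapts [NS91] and [BSS03]. Section 5 combines Thunberg's long passages near a cycle with saddle-node intermittency, for which see [HY02].

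## 2. Properties of the quadratic family

This section lists the known results that we use. Those without a reference can be found in [MS93]. Preimages are taken in $\mathbb R$, and $B_r=(-r,r)$. The continuation of a repelling cycle $\Gamma$ is written $\Gamma_b$.

2.1. **Windows.** Two windows are nested or disjoint, and there are finitely many of each period. A window of period $p\ge2$ is a closed interval. Its left endpoint is parabolic and its right endpoint is MT. A map has at most one non-repelling cycle, and such a cycle attracts the critical point and almost every other point.

By density of hyperbolicity [GS97], [Lyu97], an infinite nested sequence of windows shrinks to a point. Also, every parameter whose cycles are all repelling is a limit of superstable parameters.

Let $\mathcal N_W$ be the set of type III parameters that are interior to $W$ and lie in no smaller window. If $a\in\mathcal N_W$, or if $a$ is the right endpoint of $W$, put $A_a=C_W(a)$. Then $f_a$ is transitive on $A_a$, and

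**(P)** *the preimages of any point of $A_a$ are dense in $[-\beta,\beta]$.*

Here $-\beta\le-1$ is the outer fixed point, and $\beta>1$ if $a<2$.

In a window of period $p$, a cycle contained in $C_W(b)$ has period at least $p/2$, and an acip has entropy at most $p^{-1}\log2$. Since windows are closed, we get:

**(W)** *Let $b_n\to a$. Suppose that the critical orbits land on repelling cycles of bounded period, or that the $f_{b_n}$ have acips with entropy bounded below. Then, for large $n$, every window containing $b_n$ contains $a$.*

2.2. **Distortion and invariant measures.** Let $\phi$ be an inverse branch of $f_a^n$ on an open interval $T$. By negative Schwarzian derivative, $|\phi'|^{-1/2}$ is concave. Hence $|\phi'|$ is convex, and
$$|\phi'(y)|\le|\phi(T)|/\operatorname{dist}(y,\partial T).\tag{2.1}$$
Moreover, $\log|\phi'|$ is Lipschitz on each compact $T'\subset T$, with a constant depending only on $T$ and $T'$ (the Koebe principle).

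**(M)** *If all cycles of $f_a$ are repelling and $V$ is a neighbourhood of $0$, there are $C$ and $\theta<1$ such that, for all $b$ near $a$, the points of $I$ whose first $k$ iterates under $f_b$ avoid $V$ have measure at most $C\theta^k$.*

An acip is unique and natural, and satisfies $h(\mu_a)=\int\log|Df_a|\,d\mu_a>0$ [Led81], [BL91].

**(B)** (Blokh [Blo95, §10]) *An invariant measure of a continuous interval map whose support lies in a single $\omega$-limit set is a limit of measures $\delta_\Gamma$.*

We apply (B) to $f_a^p$ on one of the intervals of $C_W(a)$. It covers every ergodic measure, and every invariant measure if the map is transitive.

2.3. **Collet–Eckmann maps.** A CE map has an acip and only repelling cycles. So a CE parameter belongs to some $\mathcal N_W$ or is the right endpoint of a window. Every MT parameter is CE.

**(T)** (Avila [Avi02], Levin [Lev02]) *If $a$ is CE, then*
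$$\mathcal T(a):=\sum_{j\ge1}\frac{\xi_j(a)^2}{Df_a^j(1)}\ne0.$$

In particular, if $\xi_N(a)$ is a repelling periodic point with continuation $z_b$, then $\xi_N(b)-z_b$ has a simple zero at $a$.

**(F)** (Nowicki and Przytycki [NP98]) *If $a$ is CE, there are $r>0$ and $M$ such that the following holds for infinitely many $n$. Among the components of $f_a^{-(n-j)}(\xi_n+B_r)$ containing $\xi_j$, $0\le j<n$, at most $M$ contain $0$.*

**(J)** (Jakobson's theorem, in the form [MS93, Theorem V.6.1]; its transversality hypothesis is (T)) *An MT parameter is a Lebesgue density point of a set on which* (1.1) *holds with fixed $c,\lambda$.*

## 3. Landing

We first move the critical orbit onto a given cycle. We then show that, at a CE parameter, this can be done while hardly changing the acip or its entropy.

**Lemma 1.** *Let $a\in\mathcal N_W$ and let $\Gamma\subset A_a$ be a cycle. Every neighbourhood of $a$ contains a parameter $b$ whose critical orbit lands on $\Gamma_b$.*

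*Proof.* Suppose that a small interval $\omega$ around $a$ contains no such $b$. Then no preimage of $\Gamma_b$ equals $1$. By induction, using $y\mapsto\pm\sqrt{(1-y)/b}$, every preimage $x$ of $\Gamma$ continues over $\omega$ to a preimage $x(b)$ of $\Gamma_b$. It never meets $0$ or any $\xi_n(b)$.

Given $n\ge1$, use (P) to choose $x$ strictly between $0$ and $\xi_n(a)$. Then $x(b)$ separates $0$ from $\xi_n(b)$ throughout $\omega$. So $\omega$ contains no superstable parameter, contrary to §2.1. $\square$

**Lemma 2.** *If $b_n\to a$ and* (1.1) *holds at all $b_n$ with the same constants, then $\mu_{b_n}\to\mu_a$ and $h(\mu_{b_n})\to h(\mu_a)$.*

*Proof.* Let $f=f_b$ satisfy (1.1); then $b>1$. All constants below depend only on $c$ and $\lambda$.

Let $T$ be an open interval of length $4\epsilon$, let $T'$ be its middle half, and let $f^n(x)\in T'$. Suppose that the component of $f^{-n}(T)$ containing $x$ is not mapped diffeomorphically onto $T$. Take the least $k\ge1$ such that the component of $f^{-k}(T)$ containing $f^{n-k}(x)$ contains $0$.

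Then $\xi_k\in T$, and an inverse branch $\phi$ of $f^{k-1}$ on $T$ sends $\xi_k$ to $1$ and $f^n(x)$ to $f^{n-k+1}(x)$. Concavity of $|\phi'|^{-1/2}$ gives $|\phi'|\le16/D_{k-1}$ between $\xi_k$ and $f^n(x)$. These two points are less than $3\epsilon$ apart, so
$$|f^{n-k}(x)|<7\sqrt{\epsilon/D_{k-1}}.\tag{3.1}$$

We prove by induction on $n$ that
$$|f^{-n}(B_r)|\le Kr\qquad\text{for all }r>0,\tag{3.2}$$
where $K=8/\epsilon_0$ and $\epsilon_0$ is small. We always have $|f^{-n}(B_r)|\le\max(4,2r)$. This gives (3.2) with $K/2$ in place of $K$ when $r\ge\epsilon_0$.

Take $T=B_{2\epsilon}$. For a diffeomorphic inverse branch $\phi$, convexity of $|\phi'|$ gives $|\phi(B_\epsilon)|\le\frac12|\phi(B_{2\epsilon})|$. For the remaining points we use (3.1), the induction hypothesis and $D_k\le4|\xi_k|D_{k-1}$. The result is
$$\frac{|f^{-n}(B_\epsilon)|}{\epsilon}\le\frac{|f^{-n}(B_{2\epsilon})|}{2\epsilon}+14K\sum_{k:\,|\xi_k|<2\epsilon}\Big(\frac{|\xi_k|}{\epsilon}\Big)^{1/2}D_k^{-1/2}.$$
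Summing over the values $\epsilon=r,2r,4r,\dots$ below $\epsilon_0$ yields
$$\frac{|f^{-n}(B_r)|}{r}\le\frac K2+70K\sum_{k:\,|\xi_k|<2\epsilon_0}D_k^{-1/2}.$$
Since $|\xi_k|\ge D_k/(4D_{k-1})\ge c4^{-k}$, the last sum involves only large $k$. It is below $1/140$ for small $\epsilon_0$, which proves (3.2).

Now let $E\subset I$ be a Borel set, and cover $I$ by adjacent intervals $T'$ of length $2\epsilon$. By (2.1), the diffeomorphic branches contribute at most $4|E|/\epsilon$ to $|f^{-n}(E)|$. By (3.1) and (3.2), the remaining points have measure at most $C\sqrt\epsilon$. Hence $|f^{-n}(E)|\le C|E|^{1/3}$.

Averaging over $n$ gives $\mu_b(E)\le C|E|^{1/3}$ and $\mu_b(B_r)\le Kr$. By the first bound, every limit of $\mu_{b_n}$ is an acip, and so equals $\mu_a$. By the second, $\log|Df_{b_n}|$ is uniformly integrable, so the entropies converge. $\square$

**Lemma 3.** *Let $a$ be CE and let $\Gamma\subset A_a$ be a cycle on which the critical orbit does not land. There are $b_n\to a$, satisfying* (1.1) *with common constants, whose critical orbits land on $\Gamma_{b_n}$. If $a<2$, we may take $b_n>a$.*

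*Proof.* Write $f=f_a$. We first claim that there is $\rho>0$ such that, for infinitely many $k$, the map $f^k$ sends a neighbourhood $T_k$ of $1$ diffeomorphically onto $\xi_{k+1}+B_\rho$.

For $n$ as in (F), consider the radii $2^{-i}r$, $0\le i\le M$. The set of times $j<n$ at which the pullback contains $0$ decreases with $i$, and it always contains $j=0$. So it is the same set $S$ for two consecutive radii. Along a subsequence of $n$, the set $S\cup\{n\}$ has consecutive elements $j<j'$ with $j'-j\to\infty$ and $n-j'$ bounded.

Put $k=j'-j-1$. The pullback of the larger interval at time $j+1$ contains $1$, and $f^k$ maps it diffeomorphically onto the pullback at time $j'$. The point $\xi_{k+1}$ belongs to the pullback of the smaller interval at time $j'$. As $n-j'$ is bounded, the claim follows.

Pass to a subsequence on which $\xi_{k+1}\to\xi_\infty$ and $Df^k(1)$ has constant sign. By (P), choose a preimage $x$ of $\Gamma$ with $0<|x-\xi_\infty|<\rho/4$. If $a<2$, it can be chosen on either side of $\xi_\infty$. Its orbit avoids $0$, so it has an analytic continuation $x(b)$.

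Let $y_0\in T_k$ satisfy $f^k(y_0)=x$, and put $y_j=f^j(y_0)$ and $E_j=|Df^j(y_0)|$. We use the Koebe principle and the fact that $0\notin f^j(T_k)$ for $j<k$. With $C$ independent of $k$, they give
$$E_j\asymp D_j\ \ (j\le k),\qquad|1-y_0|\le C/E_k,\qquad\frac{E_j}{E_k|y_j|}\le C\ \ (j<k).\tag{3.3}$$

Continue the points $y_j$ by pulling back $x(b)$, and let $E_j(b)=|Df_b^j(y_0(b))|$. Fix a large constant $M'$. Let $\omega$ be the largest interval around $a$, within distance $M'/E_k$, on which the continuation exists and $\frac12\le E_j(b)/E_j\le2$ for all $j\le k$. On $\omega$ we have $|y_j(b)|\asymp|y_j|$. Differentiating $y_{j+1}=1-by_j^2$ gives
$$\frac{y_j'(b)}{Df_b^j(y_0(b))}=\sum_{i=j}^{k-1}\frac{y_i(b)^2}{Df_b^{i+1}(y_0(b))}+\frac{x'(b)}{Df_b^k(y_0(b))}.\tag{3.4}$$
Thus $|y_j'(b)|\le CE_je^{-\lambda j}$. Since $\partial_b\log E_j(b)=\sum_{i<j}(1/b+y_i'/y_i)$, on $\omega$ we have
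$$\Big|\log\frac{E_j(b)}{E_j}\Big|\le CM'\Big(\frac{k}{E_k}+\sum_{i<k}e^{-\lambda i}\frac{E_i}{E_k|y_i|}\Big).$$
For fixed $i$, the quotient $E_i/(E_k|y_i|)$ tends to $0$ as $k\to\infty$. By (3.3) and dominated convergence, so does the whole right side. Hence, for large $k$, $\omega$ is the entire interval of radius $M'/E_k$.

By (3.4), $y_0'(b)\to\mathcal T(a)\ne0$ uniformly on $\omega$. If $M'$ is large enough, (3.3) therefore gives $b\in\omega$ with $y_0(b)=1$. The side of $a$ on which $b$ lies is determined by the side on which we chose $x$.

The critical orbit of $f_b$ lands on $\Gamma_b$. In particular it is bounded, so $b\le2$. Finally, $D_j(b)\asymp D_j(a)$ for $j\le k$, and afterwards the critical orbit follows the fixed preperiodic orbit of $x(b)$. This gives (1.1) with constants independent of $k$. $\square$

## 4. Proof of Theorem B

Let $\mathcal Q_b^N$ be the partition of $I$ into intervals of monotonicity of $f_b^N$. For a measure $m$ of mass at most one, put $H(m,\mathcal Q)=-\sum_{Z\in\mathcal Q}m(Z)\log m(Z)$.

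Fix $N$. Since $a$ is not superstable, the zeros of $f_a^j$, $j<N$, are simple, distinct and different from $\pm1$. So $\mathcal Q_b^N$ moves continuously for $b$ near $a$, and its elements are longer than some $\delta>0$.

Consider $b=b_n$ and drop it from the notation. The mesh of $\mathcal Q^k$ tends to $0$. We can therefore choose $k$ so that the density of $\mu$ is within $1/n$, in $L^1$, of the function equal to $\mu(Z)/|Z|$ on each $Z\in\mathcal Q^k$.

Let $G$ be the set of $x$ such that $f^k(x)$ is at distance at least $\delta$ from $\partial f^k(Z)$, where $x\in Z\in\mathcal Q^k$. Put $m_n=f^k_*(\mu|_G)$. By invariance and (2.1),
$$m_n\le\mu,\qquad m_n(E)\le|E|/\delta+1/n\quad\text{for every Borel set }E.\tag{4.1}$$

For each $Z$, the set $f^k(Z\setminus G)$ meets at most four elements of $\mathcal Q^N$. Conditioning also on $\{G,I\setminus G\}$ costs at most $\log2$, so
$$Nh(\mu)\le H_\mu(f^{-k}\mathcal Q^N\mid\mathcal Q^k)\le\log2+\log4+H(m_n,\mathcal Q^N).$$

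Pass to a subsequence realizing the upper limit of the entropies, on which $m_n\to m$. By (4.1), $m\le\nu$ and $m$ is absolutely continuous. Hence $m\le\nu^{ac}$, and $H(m_n,\mathcal Q_{b_n}^N)\to H(m,\mathcal Q_a^N)$. The function $-u\log u$ has derivative at least $-1$ on $(0,1]$, so $H(m,\mathcal Q_a^N)\le H(\nu^{ac},\mathcal Q_a^N)+1$. We conclude that
$$N\limsup_n h(\mu_{b_n})\le1+\log8+H(\nu^{ac},\mathcal Q_a^N).$$
Divide by $N$ and let $N\to\infty$. $\square$

## 5. Trapping

Let $\mathcal S(a)$ be the set of limits of $\mu_b$ as $b\to a$, $b\neq a$, through superstable parameters. Let $\mathcal E_W(a)$ be the set of limits of $(\mu_b,h(\mu_b))$ as $b\to a$, $b\ne a$, through MT parameters in $\mathcal N_W$. A diagonal argument gives:

**(D)** *If $a_n\to a$, then every limit of points of $\mathcal S(a_n)$ lies in $\mathcal S(a)$, and likewise for $\mathcal E_W$.*

**Lemma 4.** *Let $a\in\mathcal N_W$, $a<2$, and suppose that its critical orbit lands on the repelling cycle $\Gamma$. Then $\delta_\Gamma\in\mathcal S(a)$, and*
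$$\big(t\mu_a+(1-t)\delta_\Gamma,\ t\,h(\mu_a)\big)\in\mathcal E_W(a)\qquad\text{for all }0\le t\le1.$$

The first assertion is Thunberg's Theorem D. For the second, we build a long loop near $\Gamma$ that few orbits enter, and tune the number of turns they make before leaving.

*Proof.* **Step 1: an interval around $0$.** Choose another cycle $\Gamma'\subset A_a$. By (P), take a preimage of $\Gamma'$ closer to $0$ than every point of $\Gamma'$ and every $\xi_j(a)$, $j\ge1$. Let $v>0$ be the least modulus along its orbit, and put $V=B_v$. The forward images of $0$ and of $\pm v$ form a finite set disjoint from $\overline V$. Let $v_b$ be the continuation of $v$, and $V_b=B_{v_b}$.

Let $z=\xi_N(a)\in\Gamma$, and let $q$ be twice its period. Let $\phi_b$ be the contracting inverse branch of $f_b^q$ at $z_b$, on a small neighbourhood $U$ of $z$.

Points arbitrarily near $z$ enter $V$, with large entry times. By (M) there is a component $L$ of the first entry domain, with entry time $r$, such that $\overline L\subset U\setminus\{z\}$. The map $f_a^r:L\to V$ is a diffeomorphism. The sets $f_a^j(\overline L)$, $j<r$, miss $\overline V$, because $\partial V$ never returns to $\overline V$.

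Choose $\hat V=B_{\hat v}$, $\hat v>v$, whose closure misses:

- the forward images of $0$ and $v$;
- the sets $f_a^j(\overline L)$, $j<r$;
- the sets $f_a^j(\overline{\phi_a(U)})$, $j\le q$.

For $b$ near $a$ this remains true for the continuations, the critical orbit being followed up to time $N$.

**Step 2: the loop.** Put $p=N+nq+r$, with $n$ large. The interval $\phi_b^n(L_b)$ is exponentially close to $z_b$. By (T), there is a parameter interval $\omega_n$, exponentially close to $a$ and not containing it, on which $\xi_N(b)$ crosses $\phi_b^n(\overline{L_b})$.

On $\omega_n$, the point $\xi_p(b)$ crosses $\overline{V_b}$, while $\xi_j(b)\notin\hat V$ for $0<j<p$. Consequently $f_b^{p-1}$ maps a neighbourhood of $1$ diffeomorphically onto $\hat V$. Its derivative $D=D_{p-1}(b)$ satisfies $\log D\asymp p$.

Let $G=\pm f_b^p$, with the sign for which $0$ is a local minimum. Since $f_b$ is even, $G^i=\pm f_b^{ip}$. Shrink $\omega_n$ so that $G(0)=0$ at one endpoint $b^*$, $G(0)=v_b$ at the other endpoint $b_0$, and $0<G(0)<v_b$ in between.

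Put $v_0=v_b$. As long as $v_i\ge G(0)$, let $v_{i+1}\ge0$ be its preimage under the increasing branch of $G$ starting at $0$. By the Koebe principle, on $[0,v_1]$,
$$G'(x)\asymp Dx,\qquad G(x)=G(0)+bDx^2\big(1+O(Dx^2)\big).\tag{5.1}$$

Let $V_1=B_{v_1}$. For $x\in\overline{V_1}$, the points $f_b^j(x)$, $0<j<p$, avoid $\hat V$. They follow $\Gamma$ except near the two ends of the loop, so
$$\frac1p\sum_{j<p}\delta_{f_b^j(x)}\to\delta_\Gamma\quad\text{uniformly as }n\to\infty.\tag{5.2}$$
The parameter $b^*$ is superstable, and (5.2) gives $\delta_\Gamma\in\mathcal S(a)$.

For each $\ell\ge1$ we now find $b_\ell$ with $v_\ell=G(0)$. Suppose that $v_{\ell-1}\ge G(0)$ between $b^*$ and $b_{\ell-1}$, with equality at $b_{\ell-1}$. Then $v_\ell-G(0)$ is continuous there, positive at $b^*$ and negative at $b_{\ell-1}$. Let $b_\ell$ be its zero nearest to $b^*$.

From now on $b=b_\ell$, so that
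$$0=v_{\ell+1}<v_\ell<\dots<v_1<v_0,\qquad G(v_{i+1})=v_i.$$
The critical orbit lands on $\partial V_b$ and then on $\Gamma'_b$. Thus $b$ is MT, and $b\in\mathcal N_W$ for large $n$ by (W). From (5.1), $v_1\asymp D^{-1/2}$ and $v_2=O(D^{-3/4})$.

**Step 3: the time spent in the loop.** Let $\Lambda_b=Df_b^q(z_b)$. As $n\to\infty$, we have $\xi_p(b)\to0$ and $(\Lambda_b/\Lambda_a)^n\to1$, uniformly in $\ell$. Linearizing $\phi_b$ therefore gives $D\sim d_n:=\text{const}\cdot\Lambda_a^n$, uniformly in $\ell$.

Put $u_i=bDv_i$ and $\tilde G(u)=bD\,G(u/(bD))$. By (5.1), there is a constant $u_*$ such that $\tilde G(u)\ge2u$ on $[u_*,u_1]$. The terms $u_i\ge u_*$, $i\geq 1$, therefore number $O(\log D)$ and have sum $O(D^{1/2})$.

On $[0,u_*]$ we have $\tilde G(u)=\tilde G(0)+u^2+o(1)$. Also $\tilde G(u)>u$, since the orbit of $0$ crosses this interval. Taking $u=\frac12$ gives $\tilde G(0)\ge\frac14-o(1)$, and hence
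$$\tilde G(u)-u\ge(u-\tfrac12)^2-o(1)\qquad\text{on }[0,u_*].$$
So, for each $\epsilon>0$, only boundedly many $u_i\le u_*$ are farther than $\epsilon$ from $\frac12$. It follows that
$$2p\sum_{i=1}^\ell v_i=\frac{p\ell}{bD}\,(1+o(1))+O(pD^{-1/2}).$$
Fix $\Theta>0$ and choose $\ell=\lceil\Theta a\,d_n/p\rceil$. Then
$$2p\sum_{i=1}^\ell v_i\to\Theta.\tag{5.3}$$

**Step 4: an induced map.** Let $R$ be the first return time to $V_b$. For $v_{i+1}<|x|<v_i$, $0\le i\le\ell$, put
$$i(x)=i,\qquad\tau(x)=ip+R(f_b^{ip}(x)),\qquad F(x)=f_b^{\tau(x)}(x).$$
Thus $F$ iterates the first return map until it has made one return starting outside $V_1$. By (M), $F$ is defined almost everywhere. Moreover $|\{R>k\}|\le C\theta^k$, with uniform constants $C$ and $\theta<1$.

We claim that every branch of every iterate of $F$ extends to a diffeomorphism onto $\hat V$. Let $f_b^m(x)$ be an image of $x$ under an iterate of $F$, and pull $\hat V$ back along this orbit. Suppose that the pullback contains $0$ at time $m-j$. Then $\xi_j\in\hat V$, so $j=ip$ with $1\le i\le\ell+1$.

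The pullback at time $m-p$ then contains $\xi_{j-p}\in\overline{V_1}$. So it is the component of $f_b^{-p}(\hat V)$ containing $0$. This forces $f_b^{m-p}(x)\in V_1$, contrary to the definition of $F$, and the claim follows.

The forward images of $\partial V_b$ and $\partial V_1$ miss $V_b$, so the branches are onto $V_b$. By the Koebe principle, the iterates of Lebesgue measure under $F$ have densities with uniformly Lipschitz logarithms. Averaging gives an $F$-invariant probability density $\psi_b$ with $\log\psi_b$ uniformly bounded and uniformly Lipschitz. Pass to a subsequence on which $\psi_b\to\psi$. Put
$$\sigma_b=\sum_{j\ge0}(f_b^j)_*\big(\psi_b\mathbf 1_{\{\tau>j\}}\,dx\big).$$
This measure is $f_b$-invariant and absolutely continuous. We will see that its mass $|\sigma_b|$ is finite, so $\mu_b=\sigma_b/|\sigma_b|$.

**Step 5: the limit measure.** We split $\sigma_b$ into three parts.

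*Points outside $V_1$.* For almost every $x\in V$, eventually $x\notin V_1$ and $R(x)$ equals the return time $R_a(x)$ for $f_a$. Because of the uniform exponential tail, this part converges to
$$\sigma=\sum_{j\ge0}(f_a^j)_*\big(\psi\mathbf 1_{\{R_a>j\}}\,dx\big).$$

*Points of $V_1$, at times $j<i(x)p$.* This part has mass
$$p\int_{V_1}i(x)\psi_b\,dx=(\psi(0)+o(1))\,2p\sum_{i=1}^\ell v_i.$$
By (5.2) and (5.3), it converges to $\psi(0)\Theta\,\delta_\Gamma$.

*Points of $V_1$, at times $j\ge i(x)p$.* For $i<\ell$, the inverse branch $G^{-i}$ is defined on $(v_2,\hat v)$. By (2.1), its derivative on $(v_1,v_0)$ is at most $CD^{1/2}$. For $i=\ell$ we apply $G^{-1}$ once more and use $G'(x)\ge cx$. In all cases
$$|G^{-i}(E)|\le CD^{1/2}|E|^{1/2}\qquad\text{for }E\subset(v_1,v_0).$$
Since $\ell\le CD$, the mass of this part is at most
$$C\sum_{k\ge0}\min\big(D^{-1/2},\,D^{3/2}\theta^{k/2}\big)=O(D^{-1/2}\log D),$$
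which tends to $0$.

Thus $\sigma_b\to\sigma+\psi(0)\Theta\,\delta_\Gamma$. The limit is $f_a$-invariant, and hence so is $\sigma$. As $\sigma$ is absolutely continuous and $\sigma|_V=\psi\,dx$, we have $\sigma=\mu_a/\mu_a(V)$. In particular, $\psi(0)>0$ depends neither on $\Theta$ nor on the subsequence. We obtain
$$\mu_b\to t\mu_a+(1-t)\delta_\Gamma,\qquad t=\frac1{1+\psi(0)\mu_a(V)\Theta}.$$

**Step 6: entropy.** By the Koebe principle, $\log|DF|$ is uniformly bounded below. Fatou's lemma gives
$$\liminf|\sigma_b|\,h(\mu_b)=\liminf\int\log|DF|\,\psi_b\,dx\ge\int\log|Df_a^{R_a}|\,\psi\,dx=\frac{h(\mu_a)}{\mu_a(V)}.$$
Since $|\sigma_b|\to1/(t\mu_a(V))$, this says that $\liminf h(\mu_b)\ge t\,h(\mu_a)$. Theorem B gives $\limsup h(\mu_b)\le t\,h(\mu_a)$.

As $\Theta$ runs over $(0,\infty)$, $t$ runs over $(0,1)$. The values $t=0,1$ follow from (D). $\square$

## 6. Proof of Theorem A

Every measure in $\mathcal L(a)$ is $f_a$-invariant. The basin of $\mu_b$ has full measure, so $\mu_b$ is carried by every closed forward invariant subset of $I$ with non-empty interior.

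In type I, the cycle has arbitrarily small trapping neighbourhoods, and these persist under perturbation. In types II and III we use $C_W(b)$, for the windows $W$ having $a$ in their interior. In all cases we get $\mathcal L(a)\subset\mathcal M_a(K_a)$.

In types I and II the set $\mathcal M_a(K_a)$ is a single point, so equality holds. In type II, the centres and right endpoints of the windows containing $a$ give (i) and (ii).

Let $a$ be of type III and $W=W(a)$. We will show that
$$\nu\in\mathcal S(a)\quad\text{and}\quad(\nu,0)\in\mathcal E_W(a)\qquad\text{for all }\nu\in\mathcal M_a(K_a).\tag{6.1}$$

Suppose first that $a\in\mathcal N_W$. By (B), the measures $\delta_\Gamma$ are dense in $\mathcal M_a(K_a)$. This convex set has no isolated points, so they remain dense if finitely many cycles are discarded. By (D), it suffices to treat $\nu=\delta_\Gamma$ with $\Gamma\ne\{-1\}$.

Lemma 1 gives $b_n\to a$ whose critical orbits land on $\Gamma_{b_n}$. For large $n$ we have $b_n<2$, and $b_n\in\mathcal N_W$ by (W). Lemma 4 at $b_n$, with $t=0$, and (D) now give (6.1).

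At an edge, (6.1) follows from the case just treated, (D) and the next lemma.

**Lemma 5.** *Let $a$ be an edge and $W=W(a)$. Then $a$ is a limit of parameters $b_n\in\mathcal N_W$. For any such sequence, every $\nu\in\mathcal M_a(K_a)$ is a limit of measures $\nu_n\in\mathcal M_{b_n}(K_{b_n})$.*

*Proof.* The maximal proper subwindows of $W$ are countably many disjoint closed intervals, and $a$ is an endpoint of one of them. By Sierpiński's theorem, a compact interval is not a countable disjoint union of two or more non-empty closed sets. So the subwindows do not cover any neighbourhood of $a$. The uncovered parameters near $a$ belong to $\mathcal N_W$.

The measures that are limits of such $\nu_n$ form a closed convex set. By (B) and the ergodic decomposition, it suffices to treat $\nu=\delta_\Gamma$. The points $\xi_1,\dots,\xi_{2p}$, where $p$ is the period of $W$, are not periodic, because $a$ is neither superstable nor the right endpoint of $W$. So $\Gamma$ lies in the interiors of the intervals forming $K_a$. If $\Gamma$ is repelling, then $\Gamma_{b_n}\subset K_{b_n}$ for large $n$, and we are done.

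There remains the parabolic cycle $\Gamma$ at a saddle-node. Let $q$ be its period. Let $P=(-|z|,|z|)$, $z\in\Gamma$, be the component of its immediate basin containing $0$. Let $U$ be a small open interval adjacent to $z$ on the repelling side.

Then $U$ contains a preimage of $z$. Otherwise no iterate of $U$ would meet $\partial P$, and since the basin is dense, some iterate of $U$ would lie in $P$. That is impossible for the points of $U$ close to $z$.

So $f_a^r(x)=z$ for some $x\in U$. Here $Df_a^r(x)\ne0$, because the critical orbit stays in the open basin. Let $\phi$ be the inverse branch of $f_a^q$ on $U$, and let $J\subset U$ be a small compact interval around $x$. For large $j$,
$$f_a^{jq+r}(\phi^j(J))=f_a^r(J)\supset\phi^j(J).$$
Hence $\phi^j(J)$ contains a periodic point. The resulting cycles lie in $K_a$ and differ from $\Gamma$, so they are repelling. Their measures tend to $\delta_\Gamma$. $\square$

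This proves the equality in Theorem A, together with (i) and (ii).

Finally, let $b$ be MT. By (J) and Lemma 2, the pair $(\mu_b,h(\mu_b))$ is a limit along CE parameters outside any given null set. If $b\in\mathcal N_W$, these parameters eventually lie in $\mathcal N_W$, by (W). So every limit of pairs along (ii) is also a limit along (iii). $\square$

## 7. Proof of Theorem C

By Theorems A and B, every limit pair belongs to the stated set. By the last paragraph of Section 6, it suffices to obtain each pair along MT parameters.

If $f_a$ has no acip, then only $\eta=0$ occurs. The result then follows from Theorem A(ii) and Theorem B.

Let $a$ be CE and $W=W(a)$. Given $(\nu,\eta)$ in the stated set, put $t=\eta/h(\mu_a)$. Then $t\mu_a\le\nu^{ac}$, so $\nu=t\mu_a+(1-t)\nu'$ for some $\nu'\in\mathcal M_a(K_a)$. We must therefore prove that
$$\big(t\mu_a+(1-t)\nu',\ t\,h(\mu_a)\big)\in\mathcal E_W(a)\qquad\text{for all }\nu'\in\mathcal M_a(K_a),\ 0\le t\le1.\tag{7.1}$$

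Suppose first that $a\in\mathcal N_W$. By (B) and (D), we may assume that $\nu'=\delta_\Gamma$ and that the critical orbit does not land on $\Gamma$. Take $b_n$ from Lemma 3. For large $n$ we have $b_n<2$, and $b_n\in\mathcal N_W$ by (W). Lemma 4 gives
$$\big(t\mu_{b_n}+(1-t)\delta_{\Gamma_{b_n}},\ t\,h(\mu_{b_n})\big)\in\mathcal E_W(b_n).$$
By Lemma 2, these pairs converge to the pair in (7.1), and (D) applies.

Otherwise $a$ is the right endpoint of a maximal proper subwindow of $W$. Apply Lemma 3 to any cycle in $A_a$ on which the critical orbit does not land, taking $b_n>a$. By (W), $b_n\in\mathcal N_W$ for large $n$. By Lemma 5, choose $\nu_n'\in\mathcal M_{b_n}(K_{b_n})$ converging to $\nu'$. The case already proved gives (7.1) for $b_n$ and $\nu_n'$. Lemma 2 and (D) then give it for $a$ and $\nu'$.

This proves Theorem C. Corollary 2 follows from (7.1) and Theorem B. $\square$
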